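\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{times}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\mean}{\mathsf{M}_\tau}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Heat transport under the maximum principle]{Heat transport under the maximum principle. The sharp double logarithm for convection at large Prandtl numbers.}
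\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{76F35, 76R10, 35Q35, 35Q79, 42A55}
\keywords{Rayleigh--B\'enard convection, Nusselt number, maximum principle, weak solutions, extremal problem}

\begin{document}

\begin{abstract}
We study the heat transport in Rayleigh--B\'enard convection between no-slip plates. We solve, up to constant factors, the extremal problem which underlies the best bounds at infinite Prandtl number. Among temperature fields which drive a Stokes flow, obey the maximum principle, carry the same heat flux at every height, and satisfy the dissipation balance, the largest Nusselt number has the order $\Ra^{1/3}(\ln\ln\Ra)^{1/6}$. We prove that the same upper bound holds for Leray--Hopf weak solutions of the three-dimensional Boussinesq system, uniformly in the horizontal periods, if the Prandtl number is at least $\Ra$ divided by a fixed power of $\ln\Ra$. The lower bound shows that the listed properties do not imply the Malkus bound $\Nus\le C\Ra^{1/3}$. In particular, it disproves the a priori estimate from which Chanillo and Malchiodi derived that bound.
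\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the amount of heat which a viscous fluid can carry between a hot lower plate and a cold upper plate. It is measured by the Nusselt number $\Nus$, the ratio of the mean heat flux to the flux in the motionless state. The strength of the heating is measured by the Rayleigh number $\Ra$. Malkus \cite{Malkus} argued that the flux is determined by thin, marginally stable layers at the plates, which leads to the law $\Nus\sim\Ra^{1/3}$. This law is expected to be most accurate when the Prandtl number $\Pra$ is large, as it is for oils and for the Earth's mantle.

In the Boussinesq approximation the velocity $u=(u_1,u_2,w)$, the pressure $p$, and the temperature $T$ satisfy
\begin{equation}\label{eq:B}
\begin{aligned}
&\frac1\Pra\big(u_t+(u\cdot\nabla)u\big)-\Delta u+\nabla p=\Ra\,Te_3,\qquad \operatorname{div}u=0,\\
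&T_t+u\cdot\nabla T-\Delta T=0
\end{aligned}
\end{equation}
for $0<z<1$. The unknowns are periodic in $x=(x_1,x_2)$, the velocity vanishes on both plates, $T=1$ at $z=0$, and $T=0$ at $z=1$.

Since the work of Howard \cite{Howard}, bounds on $\Nus$ have been obtained by retaining a few consequences of \eqref{eq:B} and estimating the flux of every field which satisfies them. For $\Pra=\infty$, formal asymptotics \cite{Chan} and computations \cite{IKP} suggested that this would give $C\Ra^{1/3}$. Constantin and Doering \cite{CD} brought in the maximum principle $0\le T\le1$ and proved this bound with the extra factor $(\ln\Ra)^{2/3}$. Doering, Otto, and Reznikoff \cite{DOR} reduced the factor to $(\ln\Ra)^{1/3}$ by the background field method, which does not use the maximum principle. The exact limit of that method is the factor $(\ln\Ra)^{1/15}$, by the results of Otto and Seis \cite{OS} and of Nobili and Otto \cite{NO}. Combining the two approaches, Otto and Seis \cite{OS} reached $(\ln\ln\Ra)^{1/3}$. More recently, Chanillo and Malchiodi \cite{CM} published a proof of the bound with no extra factor, to which we return below. At finite Prandtl number, Wang \cite{Wang2008} obtained the factor $(\ln\Ra)^{2/3}$ when $\Pra/\Ra$ is large, and Choffrut, Nobili, and Otto \cite{CNO} obtained $(\ln\Ra)^{1/3}$ for $\Pra\ge(\Ra\ln\Ra)^{1/3}$.

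The proofs in \cite{DOR,OS,CM} draw on three properties of the temperature: the maximum principle, the independence of the mean heat flux of the height, and the equality of this flux to the thermal dissipation. We call a field with these properties \emph{admissible}, the velocity being the Stokes flow which it drives (Definition~\ref{def:adm}). Let $\mathcal N(\Ra)$ be the supremum of the heat flux over admissible fields. Our main result, Theorem~\ref{thm:main}, determines its order:
\begin{equation}\label{eq:main}
c\,\Ra^{1/3}(\ln\ln\Ra)^{1/6}\le\mathcal N(\Ra)\le C\,\Ra^{1/3}(\ln\ln\Ra)^{1/6}
\end{equation}
for all large $\Ra$, in every cell which is at least as wide as it is deep. Our second result, Theorem~\ref{thm:weak}, carries the upper bound over to weak solutions of \eqref{eq:B}. With the Grashof number $\Gr=\Ra/\Pra$, it reads
\begin{equation}\label{eq:main2}
\Nus\le C\,\Ra^{1/3}\big(\ln(\Gr+\ln\Ra)\big)^{1/6}\qquad\text{for}\quad \Ra^{11/12}\le\Pra\le\infty .
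\end{equation}
The constants are universal. Estimate \eqref{eq:main2} improves on \cite{CNO} in its whole range. If $\Gr$ is bounded by a power of $\ln\Ra$, it gives the factor $(\ln\ln\Ra)^{1/6}$. To our knowledge this is the first doubly logarithmic bound at finite Prandtl number, and at $\Pra=\infty$ it halves the exponent of \cite{OS}.

The lower bound in \eqref{eq:main} is incompatible with the proof in \cite{CM}, which applies to every admissible field. In Section~\ref{sec:CM} we identify the estimate that fails. Our fields are not claimed to solve the temperature equation pointwise, so we neither prove nor disprove that solutions of \eqref{eq:B} satisfy $\Nus\le C\Ra^{1/3}$. We show that a proof of this must use more than the three properties above.

The way we handle inertia comes from the theory of attractors at large Prandtl number, due to Wang \cite{Wang2007} and developed by Kalita and \L ukaszewicz \cite{KL}. Its principle is that weak solutions can be constructed so as to obey the maximum principle. The buoyancy is then bounded independently of $\Pra$, and over long times inertia is a perturbation of relative size $\Gr$. In those works $\Gr$ is small, depending on the horizontal periods, and the conclusion is eventual regularity. We apply the principle to an auxiliary Stokes flow which serves as a test function. As a result we need no regularity of the solution, $\Gr$ may be large, and the periods play no role.

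The upper bound for Stokes flows follows the scheme of \cite{OS}, and we gain a square root from the orthogonality of different scales. The lower bound has three ingredients. First, a chain of very long waves sustains a strong flow up to the distance $(\ln\Ra)^{1/2}\Ra^{-1/3}$ from the plate, and this flow transports heat \emph{downward}. Second, the downward flux makes room for about $\ln\ln\Ra$ rolls of different sizes, whose velocities add up at the plate like a random walk. Third, every deficit of flux can be filled exactly by solving an integral equation. Test fields with many wavenumbers go back to Busse \cite{Busse}, and long waves modulated in the variable $\ln z$ appear in \cite{NO}. Our fields are two-dimensional, so \eqref{eq:main} holds in two dimensions as well.

Section~\ref{sec:stokes} contains two estimates for Stokes flows. In Section~\ref{sec:form} we define admissible fields and weak solutions and derive their mean balances. The upper bounds are proved in Section~\ref{sec:upper} and the lower bound in Section~\ref{sec:lower}. Section~\ref{sec:CM} concerns the bound without a logarithm.

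\section{Stokes flows driven by a bounded temperature.}\label{sec:stokes}

Let $\Omega=\mathbb T\times(0,1)$, where $\mathbb T=\R^2/(L_1\Z\times L_2\Z)$. We write $\av f(z)$ for the mean of $f(\cdot,z)$ over $\mathbb T$, and we put $(f,g)=\int_0^1\av{fg}\,dz$ and $\|f\|^2=(f,f)$. The space $H^j_0$ consists of the functions in $H^j(\Omega)$ whose derivatives of order less than $j$ vanish on the plates. We give $H^1_0$ the norm $\|\nabla f\|$ and denote its dual by $H^{-1}$. The letters $C$ and $c$ stand for positive universal constants. We fix a smooth nonincreasing function $\omega$ with
$$
\omega=1\ \text{ on }(-\infty,1/2],\qquad \omega=0\ \text{ on }[1,\infty),\qquad \int_0^\infty\omega=\frac34 .
$$

For $T\in L^2(\Omega)$, the vertical component of the no-slip Stokes flow with the force $\Ra\,Te_3$ is the unique solution $W=W[T]\in H^2_0$ of
\begin{equation}\label{eq:W}
\Delta^2W=-\Ra\,\Delta_xT .
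\end{equation}
The horizontal Fourier coefficients at a wave vector of length $k$ satisfy
$$
\LL_k\hat W=\Ra\,k^2\hat T,\qquad\text{where}\quad \LL_k=\Big(\frac{d^2}{dz^2}-k^2\Big)^2 .
$$
In particular $\hat W=0$ for $k=0$. The first lemma is the inequality of \cite{DOR} with a shifted weight.

\begin{lemma}\label{lem:DOR}
For every $T\in L^2(\Omega)$ and $\delta>0$,
$$
4\int_0^1\frac{\av{W^2}}{(z+\delta)^3}\,dz\le\Ra\int_0^1\frac{\av{WT}}{z+\delta}\,dz .
$$
\end{lemma}
\begin{proof}
Let $k>0$, $r=z+\delta$, and $\hat W=r^2\zeta$. Both $\zeta$ and $\zeta'$ vanish at the endpoints, so integration by parts gives
\begin{align*}
\operatorname{Re}\int_0^1\frac{\overline{\hat W}\,\LL_k\hat W}{r}\,dz
&=\int_0^1 r^3|\zeta''|^2+2k^2\big(r^3|\zeta'|^2-r|\zeta|^2\big)+k^4r^3|\zeta|^2\,dz\\
&=\int_0^1r^3|\zeta''-k^2\zeta|^2\,dz+4k^2\int_0^1r|\zeta|^2\,dz .
\end{align*}
In the second line we used $\operatorname{Re}\int r^3\zeta''\bar\zeta=-\int r^3|\zeta'|^2+3\int r|\zeta|^2$. It remains to divide by $k^2$ and sum over the wave vectors.
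\end{proof}

Two weights will be used repeatedly:
$$
m_1(z)=\frac1{z+\delta},\qquad m_2(z)=\frac2\delta\Big(1-\frac z\delta\Big)^+ .
$$

\begin{lemma}\label{lem:static}
Let $|T|\le1$, $\lambda\ge4$, and $0<\delta\le1/\lambda$. Then
$$
(W,m_2T)\le C\,\Ra\,\delta^2(\ln\lambda)^{1/2}+C\lambda^{-2}(W,m_1T).
$$
\end{lemma}
\begin{proof}
Since $m_2$ is a probability density on $(0,\delta)$, it suffices to bound $\av{W^2}^{1/2}(y)$ for $0<y\le\delta$. For $k>0$ put $q(s)=se^{-ks}$ and
$$
G(z)=\int_0^{\min\{y,z\}}q(z-s)\,q(y-s)\,ds .
$$
Then $G(0)=G'(0)=0$ and $(\frac d{dz}+k)^2G=q(y-z)\mathbf 1_{z<y}$. Hence $\LL_kG$ is the Dirac mass at $y$. As $kq\le1$, we have $0\le k^2G\le\delta$ everywhere. For $z\ge2\delta$ the formula for $G$ gives
\begin{equation}\label{eq:G}
G(z)\le\delta^2ze^{-kz/2},\qquad k^i|G^{(j)}(z)|\le C\delta^2z^{1-i-j}\quad(i+j\le3).
\end{equation}
Let $\ell=\lambda\delta$. Testing the equation for $\hat W$ with $\omega(z/\ell)G(z)$, we find
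\begin{equation}\label{eq:rep}
\hat W(y)=\Ra\int_0^\ell k^2G\,\omega(z/\ell)\,\hat T\,dz-\int_{\ell/2}^\ell R\,\hat W\,dz .
\end{equation}
Here $R$ collects the terms with derivatives of the cutoff, and $|R|\le C\delta^2\ell^{-3}$ by \eqref{eq:G}.

We estimate the $\ell^2$ norm of \eqref{eq:rep} over the wave vectors. The range $z<2\delta$ in the first integral contributes at most $2\Ra\,\delta^2$. By \eqref{eq:G} we have $\int_{2\delta}^\infty zk^4G^2\,dz\le C\delta^4$ for every $k$. The Cauchy--Schwarz inequality therefore bounds the contribution of the range $2\delta<z<\ell$ by
$$
C\,\Ra\,\delta^2\Big(\int_{2\delta}^\ell\av{T^2}\,\frac{dz}z\Big)^{1/2}\le C\,\Ra\,\delta^2(\ln\lambda)^{1/2}.
$$
By Lemma~\ref{lem:DOR}, the last integral in \eqref{eq:rep} contributes at most
$$
\frac{C\delta^2}{\ell}\Big(\int_0^1\frac{\av{W^2}}{(z+\delta)^3}\,dz\Big)^{1/2}
\le\frac{C\delta}\lambda\big(\Ra\,(W,m_1T)\big)^{1/2}\le C\,\Ra\,\delta^2+C\lambda^{-2}(W,m_1T).
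$$
The sum of the three contributions gives the assertion.
\end{proof}

\section{Formulation of the two problems and mean balances.}\label{sec:form}

\noindent\textbf{The extremal problem.} We retain the following consequences of the temperature equation.

\begin{definition}\label{def:adm}
A function $T\in H^1(\Omega)$ with $T=1$ at $z=0$ and $T=0$ at $z=1$ is \emph{admissible}, with Nusselt number $N$, if
\begin{itemize}
\item[(i)] $0\le T\le1$,
\item[(ii)] $\av{WT}-\av T'=N$ for a.e. $z\in(0,1)$, where $W=W[T]$,
\item[(iii)] $\|\nabla T\|^2=N$.
\end{itemize}
The supremum of $N$ over all admissible functions is denoted by $\mathcal N(\Ra)$.
\end{definition}

The balance of kinetic energy is not listed, because the Stokes equations hold exactly. If $m\ge0$ is Lipschitz and nonincreasing on $[0,1]$, then (i) and the boundary values imply
\begin{equation}\label{eq:cond}
-m(0)\le\int_0^1m\av T'\,dz=-m(0)-\int_0^1m'\av T\,dz\le0 .
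\end{equation}

\noindent\textbf{Weak solutions.} Let $V$ be the space of divergence-free fields in $(H^1_0)^3$, let $H$ be its closure in $L^2(\Omega)^3$, and put $\epsilon=1/\Pra$. Duality pairings are also written as $(\cdot,\cdot)$.

\begin{definition}\label{def:weak}
A pair $(u,T)$ is a \emph{weak solution} of \eqref{eq:B} if, with $\theta=T-(1-z)$,
\begin{itemize}
\item $u\in L^2_{loc}([0,\infty);V)\cap C_w([0,\infty);H)$ and $u_t\in L^{4/3}_{loc}([0,\infty);V')$,
\item $\theta\in L^2_{loc}([0,\infty);H^1_0)$, $T_t\in L^{4/3}_{loc}([0,\infty);H^{-1})$, and $0\le T\le1$,
\end{itemize}
if for a.e. $t>0$, all $v\in V$, and all $\varphi\in H^1_0$,
\begin{align}
&\epsilon(u_t,v)+\epsilon((u\cdot\nabla)u,v)+(\nabla u,\nabla v)=\Ra\,(T,v_3),\label{eq:mom}\\
&(T_t,\varphi)=(Tu-\nabla T,\nabla\varphi),\label{eq:heat}
\end{align}
and if for every $\tau>0$,
\begin{equation}\label{eq:energy}
\frac\epsilon2\|u(\tau)\|^2+\int_0^\tau\|\nabla u\|^2\,dt\le\frac\epsilon2\|u(0)\|^2+\Ra\int_0^\tau(T,w)\,dt .
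\end{equation}
\end{definition}

Such solutions exist for all $u(0)\in H$ and all initial temperatures with values in $[0,1]$. They are obtained from a Galerkin scheme in which the temperature equation is left undiscretized, see \cite[Sections 3 and 4.1]{KL}. For $\Pra=\infty$ we delete the terms with $\epsilon$ and the requirements on the time regularity of $u$. We write $\mean f=\frac1\tau\int_0^\tau f\,dt$ and define
$$
\Nus_\tau=1+\mean(w,T),\qquad \Nus=\limsup_{\tau\to\infty}\Nus_\tau .
$$

\noindent\textbf{Mean balances.} In what follows, $o(1)$ and $O(\tau^{1/2})$ refer to the limit $\tau\to\infty$, with the solution and all parameters fixed.

\begin{lemma}\label{lem:balance}
For every weak solution, $\Nus$ is finite, $\epsilon\|u(\tau)\|=O(\tau^{1/2})$, and
\begin{equation}\label{eq:diss}
\mean\big(\|\nabla u\|^2+\|T_t\|^2_{H^{-1}}\big)\le C\,\Ra\,\Nus+o(1).
\end{equation}
If $m\ge0$ is Lipschitz and nonincreasing, then
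\begin{equation}\label{eq:flux}
-m(0)+o(1)\le\mean(w,mT)-\Nus_\tau\int_0^1m\,dz\le o(1).
\end{equation}
\end{lemma}
\begin{proof}
We have $|(T,w)|\le\|\nabla u\|$. The first two claims, and the bound on $\nabla u$ in \eqref{eq:diss}, follow from this and \eqref{eq:energy}. Since $(\nabla T,\nabla\varphi)=(\nabla\theta,\nabla\varphi)$ for $\varphi\in H^1_0$, equation \eqref{eq:heat} gives $\|T_t\|_{H^{-1}}\le\|u\|+\|\nabla\theta\|$. We may therefore take $\varphi=\theta$, and we get
$$
\frac12\frac d{dt}\|\theta\|^2+\|\nabla\theta\|^2=(w,\theta)\le\|\nabla u\|\,\|\nabla\theta\| .
$$
Thus $\mean\|\nabla\theta\|^2\le\mean\|\nabla u\|^2+o(1)$, which proves \eqref{eq:diss}. Next take $\varphi(z)=\int_0^zm-z\int_0^1m$ in \eqref{eq:heat} and average in time. The result is
$$
\mean(wT-T_z,m)=\Nus_\tau\int_0^1m\,dz+o(1),
$$
and \eqref{eq:flux} follows from \eqref{eq:cond}.
\end{proof}

\section{Upper bounds.}\label{sec:upper}

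\subsection{Admissible temperatures.} For admissible fields Lemma~\ref{lem:static} applies directly.

\begin{theorem}\label{thm:upper}
There are universal constants $C$ and $\Ra_0$ such that $\mathcal N(\Ra)\le C\,\Ra^{1/3}(\ln\ln\Ra)^{1/6}$ for $\Ra\ge\Ra_0$.
\end{theorem}
\begin{proof}
By (ii) and \eqref{eq:cond} we have $N\le2/\delta+(W,m_2T)$ and $(W,m_1T)\le N\ln(1+1/\delta)$. Hence
$$
N\le\frac2\delta+C\,\Ra\,\delta^2(\ln\lambda)^{1/2}+C\lambda^{-2}N\ln(1+1/\delta).
$$
Take $\lambda=\ln\Ra$ and $\delta=\Ra^{-1/3}(\ln\lambda)^{-1/6}$. For large $\Ra$ the last term is at most $N/2$.
\end{proof}

\subsection{Estimates of the inertial terms.} To treat weak solutions we compare $w(t)$ with $W(t)=W[T(t)]$. The comparison needs an elliptic estimate which is uniform in the periods.

\begin{lemma}\label{lem:plate}
Let $\psi\in H^2_0\cap H^4(\Omega)$ satisfy $\Delta^2\psi=\partial_zF$, where $|F(x,z)|\le F_*(z)$. Then
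$$
\|\nabla^2\psi\|_{L^\infty}\le C\|F_*\|_{L^4(0,1)} .
$$
\end{lemma}
\begin{proof}
Extend $\psi$ and $F$ periodically to $\Sigma=\R^2\times(0,1)$. Fix $x_0\in\R^2$ and put $Q_R=\{|x-x_0|<R\}\times(0,1)$. For $0<\gamma\le1$, the weight $\rho=\exp(-\gamma(1+|x-x_0|^2)^{1/2})$ satisfies $|\nabla\rho|+|\nabla^2\rho|\le C\gamma\rho$. In the norm $|\cdot|_2$ of $L^2(\Sigma)$, the Poincar\'e inequality in $z$ gives $|\rho\psi|_2\le|\rho\nabla\psi|_2\le|\rho\nabla^2\psi|_2$. Multiplying the equation by $\rho^2\psi$, we obtain
$$
(1-C\gamma)\,|\rho\nabla^2\psi|_2^2\le|\rho F|_2\,|\rho\nabla^2\psi|_2 .
$$
A small universal $\gamma$ yields $\|\psi\|_{H^2(Q_3)}\le C\|F_*\|_{L^4}$.

Choose a smooth bounded domain $D$ of fixed shape with $Q_3\subset D\subset\Sigma$. We use the standard estimate for the clamped plate, see \cite[Chapter 2]{GGS}: if $2\le p<\infty$, $\varphi\in H^2_0(D)$, and $\Delta^2\varphi\in W^{-1,p}(D)$, then $\|\varphi\|_{W^{3,p}(D)}\le C_{p,D}\|\Delta^2\varphi\|_{W^{-1,p}(D)}$. For a fixed cutoff $\chi(x)$ supported in $\{|x-x_0|<R\}$, $R\le3$, we have
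$$
\|\Delta^2(\chi\psi)\|_{W^{-1,p}(D)}\le C\big(\|F\|_{L^p(Q_R)}+\|\psi\|_{W^{2,p}(Q_R)}\big).
$$
With $p=2$ and $R=3$ this bounds $\psi$ in $H^3(Q_2)\subset W^{2,4}(Q_2)$. With $p=4$ and $R=2$ it then bounds $\psi$ in $W^{3,4}(Q_1)\subset W^{2,\infty}(Q_1)$. The point $x_0$ was arbitrary.
\end{proof}

For a Lipschitz function $m$ on $[0,1]$ we put
$$
[m]=\Big\|\int_z^1|m|\Big\|_{L^4(0,1)}+\big\|\,z|m|+z^2|m'|\,\big\|_{L^2(0,1)} .
$$
Note that $[m_1]\le C$ and $[m_2]\le C\delta^{1/4}$ for $0<\delta\le1$.

\begin{lemma}\label{lem:inertia}
For every weak solution and every Lipschitz function $m$,
$$
\big|\mean(W-w,mT)\big|\le C\,[m]\,\Gr\,\Nus+o(1).
$$
\end{lemma}
\begin{proof}
If $\epsilon=0$, then $w=W$. Let $\epsilon>0$.

\noindent\textbf{Step 1.} \emph{The test field.} For $f\in L^2(\Omega)$ let $\psi\in H^2_0\cap H^4(\Omega)$ solve $\Delta^2\psi=mf$, and put
$$
\mathcal Bf=(\nabla_x\psi_z,-\Delta_x\psi)=\nabla\psi_z-e_3\Delta\psi .
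$$
Then $\mathcal Bf\in V$, and $(\nabla v,\nabla\mathcal Bf)=(v_3,mf)$ for all $v\in V$. The field $Z(t)=\mathcal BT(t)$ is therefore bounded in $V$. By \eqref{eq:W},
$$
\Ra\,(T,Z_3)=-\Ra\,(T,\Delta_x\psi)=(\Delta W,\Delta\psi)=(W,mT).
$$
So \eqref{eq:mom} with $v=Z(t)$ reads
\begin{equation}\label{eq:compare}
(W-w,mT)=\epsilon((u\cdot\nabla)u,Z)+\epsilon(u_t,Z).
\end{equation}

\noindent\textbf{Step 2.} \emph{The convective term.} We have $mT=\partial_zF$ with $F=-\int_z^1mT$. By the maximum principle $|F|\le\int_z^1|m|$, and Lemma~\ref{lem:plate} gives $\|Z\|_{L^\infty}\le C[m]$. Hence
\begin{equation}\label{eq:conv}
|((u\cdot\nabla)u,Z)|\le C[m]\,\|\nabla u\|^2 .
\end{equation}

\noindent\textbf{Step 3.} \emph{The time derivative.} For $v\in V$ let $Y\in H^2_0$ solve $\Delta^2Y=-\Delta v_3$. Then $(v,\mathcal Bf)=-(v_3,\Delta\psi)=(mY,f)$. We claim that $\|Y\|_{H^3}\le C\|\nabla v\|$. For each Fourier coefficient, with norms in $L^2(0,1)$, testing with $\hat Y$ gives
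$$
\|\hat Y''\|^2+2k^2\|\hat Y'\|^2+k^4\|\hat Y\|^2\le\|\hat v_3\|^2 .
$$
This controls all the required derivatives except $\hat Y'''$. The function $P=\hat Y''-2k^2\hat Y+\hat v_3$ satisfies $P''=k^2(\hat v_3-k^2\hat Y)$. Thus $\|P\|\le C\|\hat v_3\|$ and $\|P''\|\le Ck^2\|\hat v_3\|$, and by interpolation $\|P'\|\le C(1+k)\|\hat v_3\|$. The claim follows.

In particular $\av{|\nabla^2Y|^2}(z)\le C\|\nabla v\|^2$ for all $z$. As $Y$ and $\nabla Y$ vanish at $z=0$, we get $\av{|\nabla Y|^2}^{1/2}\le Cz\|\nabla v\|$ and $\av{Y^2}^{1/2}\le Cz^2\|\nabla v\|$. Therefore $\|\nabla(mY)\|\le C[m]\|\nabla v\|$. This means that $\mathcal B$ extends to an operator from $H^{-1}$ to $V'$ of norm at most $C[m]$. Consequently $Z_t=\mathcal BT_t\in L^2_{loc}([0,\infty);V')$ and $Z\in C([0,\infty);H)$.

Time mollifications of $Z$ converge in $L^4(0,\tau;V)\cap C([0,\tau];H)$, and their derivatives converge in $L^2(0,\tau;V')$. So we may integrate by parts:
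$$
\Big|\int_0^\tau(u_t,Z)\,dt\Big|\le\Big|(u,Z)\big|_0^\tau\Big|+C[m]\int_0^\tau\|\nabla u\|\,\|T_t\|_{H^{-1}}\,dt .
$$
The boundary term is $O(\tau^{1/2})$. We insert this estimate and \eqref{eq:conv} into \eqref{eq:compare}, and conclude by \eqref{eq:diss} and $\epsilon\Ra=\Gr$.
\end{proof}

\subsection{The bound for weak solutions.} We can now repeat the proof of Theorem~\ref{thm:upper} with error terms.

\begin{theorem}\label{thm:weak}
There are universal constants $C$ and $\Ra_0$ with the following property. If $\Ra\ge\Ra_0$ and $\Ra^{11/12}\le\Pra\le\infty$, then for all periods $L_1,L_2$ every weak solution satisfies
$$
\Nus\le C\,\Ra^{1/3}\big(\ln(\Gr+\ln\Ra)\big)^{1/6}.
$$
\end{theorem}
\begin{proof}
By \eqref{eq:flux} and Lemma~\ref{lem:inertia},
\begin{align*}
&\Nus_\tau\le\frac2\delta+\mean(W,m_2T)+C\delta^{1/4}\Gr\,\Nus+o(1),\\
&\mean(W,m_1T)\le\Nus_\tau\ln(1+1/\delta)+C\,\Gr\,\Nus+o(1).
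\end{align*}
We apply Lemma~\ref{lem:static} at a.e. time, average, and let $\tau\to\infty$. This gives
$$
\Nus\le\frac2\delta+C\,\Ra\,\delta^2(\ln\lambda)^{1/2}+C\Big(\delta^{1/4}\Gr+\frac{\ln(1+1/\delta)+\Gr}{\lambda^2}\Big)\Nus .
$$
Take $\lambda=\Gr+\ln\Ra$ and $\delta=c_0\Ra^{-1/3}(\ln\lambda)^{-1/6}$. Since $\Gr\le\Ra^{1/12}$, for large $\Ra$ we have $4\le\lambda\le1/\delta$, and the last bracket is at most $c_0^{1/4}+1/\lambda$. For a small universal $c_0$ and large $\Ra$, the last term is at most $\Nus/2$.
\end{proof}

\section{The lower bound.}\label{sec:lower}

\subsection{Scaling and notation.}\label{sec:scaling} Throughout this section $L_1\ge1$, and $h=\Ra^{1/3}$ is large. We multiply all lengths by $h$ and divide $W$ by $h$. The layer becomes $0<z<h$, and \eqref{eq:W} becomes $\Delta^2W=-\Delta_xT$. With $\nu=N/h$, conditions (ii) and (iii) of Definition~\ref{def:adm} take the form
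\begin{equation}\label{eq:adm}
\av{WT}-\av T'\equiv\nu,\qquad\int_0^h\av{|\nabla T|^2}\,dz=\nu .
\end{equation}
Our fields depend only on $z$ and $x_1$, and we write $x$ for $x_1$. We put
$$
d(z)=\min\{z,h-z\},\qquad k_0=\frac{2\pi}{L_1h}\le\frac{2\pi}h,\qquad B=(\ln h)^{1/2}.
$$

By a \emph{pair} we mean a solution $(T,W)$ of $\Delta^2W=-T_{xx}$, with $W=W_z=0$ on the plates, which is a finite cosine series in $x$ whose wavenumbers are positive multiples of $k_0$. Its \emph{flux} is the function $\av{WT}(z)$. The fluxes of pairs with no common wavenumber add. A pair is \emph{even} if its wavenumbers are even multiples of $k_0$. A \emph{profile} $v(z)$ with $v=v'=0$ on the plates generates the pair
\begin{equation}\label{eq:mode}
(T,W)=\big(k^{-1}\LL_kv,\ kv\big)\cos kx,\qquad\text{with the flux}\quad\tfrac12\,v\,\LL_kv .
\end{equation}

\subsection{Pairs with a prescribed nonnegative flux.} The next lemma reduces the first identity in \eqref{eq:adm} to an inequality.

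\begin{lemma}\label{lem:fill}
Let $\Phi\in C^2([0,h])$ be nonnegative, vanish where $d\le1$, and satisfy $|\Phi''|\le\sigma^2$. Let $p\in\{1,3\}$. There is a pair with the flux $\Phi$ and wavenumbers in $(p+4\Z)k_0$, such that $T\in C^1$, $T=0$ where $d\le1$, and
$$
|T|\le C\sigma,\qquad\int_0^h\av{|\nabla T|^2}\,dz\le C\sigma^2 .
$$
\end{lemma}
\begin{proof}
For $j\in\Z$ let $d_j=\frac h2(1.1)^{-|j|}$. Let $I_j$ be the closed interval of length $d_j/4$ centered at $d_j$ if $j\le0$, and at $h-d_j$ if $j>0$. These intervals cover $(0,h)$ with bounded overlap. We have $|\Phi'|\le\sigma^2d$ and $\Phi\le\sigma^2d^2$. A partition of unity thus gives $\Phi=\sum\Phi_j$, where $\Phi_j\ge0$ is supported in $I_j$ and
$$
|\Phi_j'|\le C\sigma^2d_j,\qquad|\Phi_j''|\le C\sigma^2 .
$$
We discard the terms which vanish identically. The remaining ones have $d_j\ge1/2$.

Let $A$ be a large universal constant. The intervals $[A/d_j,1.05A/d_j]$ are disjoint for different $|j|$, and each contains at least two points of $(p+4\Z)k_0$. We choose from them pairwise distinct wavenumbers $\kappa_j$ in this set.

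Fix $j$ and write $\kappa=\kappa_j$. Let $G(z,s)$ be the Green function of $\LL_\kappa$ on $(0,h)$ with clamped ends, and let $E(z)=\frac14\kappa^{-3}(1+\kappa|z|)e^{-\kappa|z|}$ be the fundamental solution on the line. The difference $G(z,s)-E(z-s)$ is a combination of $e^{-\kappa z}$, $\kappa ze^{-\kappa z}$, and their reflections about $h/2$. Since $\kappa h$ is large, the boundary conditions bound the four coefficients by $C\kappa^{-3}(1+\kappa d(s))e^{-\kappa d(s)}$. For $z,s\in I_j$ we have $\kappa d(s)\ge7A/8$ and $\kappa|z-s|\le A/3$. So, once $A$ is fixed large enough, the kernel $K=\kappa^2G$ satisfies
\begin{equation}\label{eq:K}
c_1d_j\le K\le C_1d_j,\qquad|\partial_zK|\le C_1\qquad\text{on }I_j\times I_j,
\end{equation}
with universal $c_1,C_1>0$.

For a positive function $y\in C(I_j)$ define
$$
(\mathcal Ky)(z)=2\int_{I_j}K(z,s)\,\frac{\Phi_j(s)}{y(s)}\,ds .
$$
By \eqref{eq:K}, the map $y\mapsto\mathcal Ky/\max\mathcal Ky$ is continuous and compact, and it sends the convex set $\{c_1/C_1\le y\le1\}$ into itself. Schauder's theorem gives a solution of $\mathcal Ky=\gamma y$ with $\gamma>0$. As $\mathcal K$ is homogeneous of degree $-1$, the function $y_j=\gamma^{1/2}y$ satisfies $\mathcal Ky_j=y_j$. By \eqref{eq:K} again,
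$$
c\,d_j\int\Phi_j\le y_j^2\le C\,d_j\int\Phi_j,\qquad|y_j'|\le Cy_j/d_j .
$$
Put $\vartheta_j=2\Phi_j/y_j$, extended by zero. The temperature $\vartheta_j\cos\kappa_jx$ drives a velocity which equals $y_j\cos\kappa_jx$ on $I_j$, so its flux is exactly $\Phi_j$. Moreover,
$$
\Phi_j^2\le2\sup|\Phi_j'|\int\Phi_j\le C\sigma^2d_j\int\Phi_j,\qquad\int(\Phi_j')^2=-\int\Phi_j\Phi_j''\le C\sigma^2\int\Phi_j .
$$
Hence $|\vartheta_j|\le C\sigma$ and $\int(\vartheta_j')^2+\kappa_j^2\vartheta_j^2\,dz\le C\sigma^2/d_j$. Since $\sum1/d_j\le C$, the function $T=\sum\vartheta_j\cos\kappa_jx$ has all the required properties.
\end{proof}

\subsection{Long waves with negative flux.} The integral of the flux of a nonzero pair is positive. We construct a pair whose flux is of order $-z^2$ up to the height $B$, while its positive part stays bounded.

\begin{lemma}\label{lem:chain}
There is a smooth even pair, with wavenumbers at most $1/B$, which vanishes for $z\ge h^{1/2}$ and satisfies $|W|\le Cz^2$, and whose temperature $T$ and flux $F$ satisfy
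\begin{align}
&|T|\le C\min\{1,z\},\qquad|\nabla T|\le\frac C{1+z},\label{eq:T1}\\
&|F''|\le C\ \text{ and }\ F\le C\ \text{ on }[0,h],\qquad F\le-cz^2\ \text{ on }[1,B].\label{eq:F1}
\end{align}
\end{lemma}
\begin{proof}
We first work in the variable $r=z/B$. Put $s=\ln(e+r)$ and $\mu=(e+r)^{-2}s^{-3/2}$.

\noindent\textbf{Step 1.} \emph{The profiles.} Define $f$ by $f(0)=f'(0)=0$, $f''(0)=1$, and $f'''(r)=\int_r^\infty\mu$. Then $0<f'''\le(e+r)^{-1}s^{-3/2}$, and so
$$
f''''=-\mu,\qquad1\le f''\le3,\qquad\tfrac12r^2\le f\le\tfrac32r^2,\qquad|f^{(j)}|\le Cr^{2-j}\quad(j\le6).
$$
Fix $\chi\in C_c^\infty(-1,1)$, equal to $1$ near $0$, with $\sum_{n\in\Z}\chi(\alpha-n)^2=1$ for all $\alpha\in\R$. Let $\alpha(r)=10\ln s$. Let $n_0$ be a large universal integer, chosen in Step~2, and define $r_0$ by $\alpha(r_0)=n_0$. For $n\ge n_0$ put $\chi_n(r)=\chi(\alpha(r)-n)$, except that $\chi_{n_0}=1$ on $[0,r_0]$. At most two of these functions are nonzero at any point, and
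\begin{equation}\label{eq:chi}
\sum_{n\ge n_0}\chi_n^2=1,\qquad|\chi_n^{(j)}|\le Cr^{-j}s^{-1}\quad(1\le j\le6).
\end{equation}
Let $\bar\kappa_n=\exp(-\frac32e^{n/10})$, and let $\kappa_n$ be any number in $[\bar\kappa_n,2\bar\kappa_n]$. For large $n_0$ these numbers are distinct and less than $1$. Since $\frac43<\frac32e^{-1/10}$ and $\frac32e^{1/10}<\frac53$, we have
\begin{equation}\label{eq:kappa}
(e+r)^{-5/3}\le\bar\kappa_n\le\kappa_n\le2(e+r)^{-4/3}\qquad\text{for }r\in\operatorname{supp}\chi_n,\ r\ge r_0 .
\end{equation}
We set $v_n=f\chi_n$ and $Q=\sum_nv_n\LL_{\kappa_n}v_n$.

\noindent\textbf{Step 2.} \emph{The function $Q$ is nonpositive.} Differentiating the identity in \eqref{eq:chi} $j$ times, we get
$$
2\sum_n\chi_n\chi_n^{(j)}=-\sum_{0<i<j}\binom ji\sum_n\chi_n^{(i)}\chi_n^{(j-i)}=O(r^{-j}s^{-2})\qquad(1\le j\le4).
$$
The Leibniz rule then gives $\sum v_nv_n''''=-f\mu+O(s^{-2})$. For $r\ge r_0$ the terms of $Q$ which contain $\kappa_n$ are $O(r^{-2/3})$, by \eqref{eq:kappa}. The implied constants do not depend on $n_0$, and $f\mu\ge\frac14s^{-3/2}$ for large $r$. We can therefore fix $n_0$ so that $Q\le0$ on $[r_0,\infty)$, and also $r_0\ge1$ and $\kappa_{n_0}r_0\le1$. On $[0,r_0]$ only one profile is present, and
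\begin{equation}\label{eq:Qnear}
Q=-f\mu-\kappa_{n_0}^2f\,\big(2f''-\kappa_{n_0}^2f\big)\le-f\mu .
\end{equation}

\noindent\textbf{Step 3.} \emph{Truncation.} Let $S=\frac13\ln h$ and $\tilde v_n=\omega(s/S)v_n$. These functions vanish for $r\ge h^{1/3}$, so only finitely many are nonzero, and these have $\bar\kappa_n\ge h^{-5/9}$. We may thus choose $\kappa_n$ so that $\kappa_n/B$ is an even multiple of $k_0$. For $j\ge1$ the $j$-th derivative of $\omega(s/S)$ is $O(r^{-j}/S)$. Consequently
$$
\tilde Q:=\sum_n\tilde v_n\LL_{\kappa_n}\tilde v_n=\omega(s/S)^2Q+O(1/S)\le C/S,
$$
and $\tilde Q=Q$ on $[0,r_0]$. We add the pairs \eqref{eq:mode} with the wavenumbers $\kappa_n/B$ and the profiles $B^3\tilde v_n(z/B)$. The result is
$$
T=\sum_n\Theta_n(r)\cos\frac{\kappa_nx}B,\qquad W=B^2\sum_n\kappa_n\tilde v_n(r)\cos\frac{\kappa_nx}B,\qquad F=\tfrac12B^2\tilde Q(r),
$$
where $\Theta_n=\kappa_n^{-1}\LL_{\kappa_n}\tilde v_n$. This pair vanishes for $z\ge Bh^{1/3}$, and $|W|\le Cz^2$. We have $F\le CB^2/S\le C$, while \eqref{eq:Qnear} gives $F\le-cz^2$ for $z\le B$.

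For $r\ge r_0$ and $j\le2$ we have $|(\LL_{\kappa_n}\tilde v_n)^{(j)}|\le Cr^{-2-j}$. Together with \eqref{eq:kappa}, this yields $|\tilde Q''|\le C$ and
$$
|\Theta_n|+r|\Theta_n'|+r\kappa_n|\Theta_n|\le Cr^{-1/3}.
$$
On $[0,r_0]$ the functions $\tilde Q$ and $\Theta_{n_0}$ are bounded in $C^2$ by a universal constant. Hence $|F''|\le C$ and $|T|+(B+z)|\nabla T|\le C$.

\noindent\textbf{Step 4.} \emph{The boundary value.} At the plate $T=b\cos kx$, where $k=\kappa_{n_0}/B$ and $|b|\le C$. We add the pair \eqref{eq:mode} with this $k$ and the profile $-\frac1{24}bkz^4\omega(z)$. This makes $T$ vanish at $z=0$. It changes the pair only for $z<1$, by functions whose derivatives up to order two are bounded. All the assertions now hold.
\end{proof}

\subsection{A strong flow near the plate.} We use the negative flux to accommodate many rolls of different sizes.

\begin{lemma}\label{lem:rolls}
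There is a smooth even pair $(T_1,W_1)$ which vanishes for $z\ge h^{1/2}$, and whose temperature $T_1$ and flux $F_1$ satisfy \eqref{eq:T1} and \eqref{eq:F1}. There are also a number $M$ with $c\ln B\le M^2\le C\ln B$, and a cosine pol\-y\-no\-mi\-al $g(x)$ with $|g|\le2$, such that
\begin{itemize}
\item[(i)] the wavenumbers of $g$ are even multiples of $k_0$ in $(0,3B^{-1/2}]$,
\item[(ii)] for $z\le B^{1/2}/4$, the function $T_1(\cdot,z)$ has no wavenumber in common with $g$, and
$$
|W_1|\le CM^2z^2,\qquad\av{W_1g}=Mz^2\big(1+O(z^2/B)\big).
$$
\end{itemize}
\end{lemma}
\begin{proof}
Choose an even multiple $k_*$ of $k_0$ in $[1/B,2/B]$. Let $J=\lfloor\frac12\log_4B\rfloor$ and $k_j=4^jk_*$ for $1\le j\le J$, so that $4/B\le k_j\le2B^{-1/2}$. Put $P(\zeta)=\omega(\zeta)\,\zeta\sinh\zeta$. Since $\LL_1(\zeta\sinh\zeta)=0$, the function $\LL_1P$ is supported in $[1/2,1]$. To the pair of Lemma~\ref{lem:chain} we add
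$$
a\sum_{j=1}^J\Big((\LL_1P)(k_jz),\ k_j^{-2}P(k_jz)\Big)\cos k_jx .
$$
The added temperatures are supported in the disjoint layers $1/2\le k_jz\le1$, which lie in $[B^{1/2}/4,B/4]$. So \eqref{eq:T1} is preserved. The added flux is supported in the same layers, it is at most $Ca^2z^2$, and its second derivative is at most $Ca^2$ in modulus. A small universal $a>0$ therefore preserves \eqref{eq:F1}.

For $g$ we take a classical complex Riesz product, cf. \cite{Zygmund},
\begin{equation}\label{eq:riesz}
g(x)=\operatorname{Im}\prod_{j=1}^J\big(1+iJ^{-1/2}\cos k_jx\big).
\end{equation}
Then $|g|\le(1+1/J)^{J/2}<2$. The sums $\sum\varepsilon_jk_j$ with $\varepsilon_j\in\{0,\pm1\}$ are pairwise distinct. Hence $g$ has mean zero, and its coefficient at $\cos k_jx$ is $J^{-1/2}$. Its wavenumbers are multiples of $k_1>1/B$ and do not exceed $\frac43k_J$. For $z\le B^{1/2}/4$ we get
$$
\av{W_1g}=\frac a{2\sqrt J}\sum_{j=1}^J\frac{z\sinh k_jz}{k_j},
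$$
and the assertions follow with $M=a\sqrt J/2$.
\end{proof}

\subsection{The boundary layer and the main theorem.} It remains to correlate the temperature near the plate with the strong flow, and to restore the constraints.

\begin{lemma}\label{lem:final}
For all large $h$ there is an admissible temperature with $\nu\ge c(\ln\ln h)^{1/6}$.
\end{lemma}
\begin{proof}
Let $\eta\in(0,1)$ be a small universal constant, to be fixed in Steps 3 and 4. The constants $C$ below do not depend on $\eta$, and $h$ is large depending on $\eta$. With $M$ from Lemma~\ref{lem:rolls} we put
$$
\nu=(\eta^2M)^{1/3},\qquad\delta=\frac2{3\nu}.
$$
Thus $\nu$ has the order $(\ln\ln h)^{1/6}$. In particular $\nu\to\infty$, and every fixed power of $\nu$ is $o(B^{1/4})$.

\noindent\textbf{Step 1.} \emph{The boundary layer.} Define
$$
\vartheta(z)=\eta\,\frac{\omega(z/\nu)-\omega(z/\delta)}{(\nu z)^2},\qquad
\psi(z)=\omega(z/\nu^3)\int_0^z\frac{(z-s)^3}6\,\vartheta(s)\,ds .
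$$
The function $\vartheta$ is supported in $[\delta/2,\nu]$, and
$$
|\vartheta|\le C\eta,\qquad\int|\vartheta|\le C\eta/\nu,\qquad\int(\vartheta')^2\le C\eta^2\nu .
$$
So $\psi$ is supported in $[\delta/2,\nu^3]$, and $\psi''''=\vartheta$ for $z\le\nu^3/2$. For $z\ge\nu^3/2$ and $j\le6$ we have $|\psi^{(j)}|\le C\eta\nu^{-1}z^{3-j}$. Since $\eta M=\nu^3/\eta$, it follows that
$$
\eta Mz^2\psi''''=\nu\omega(z/\nu)-\nu\omega(z/\delta)+F_c,
$$
where $F_c$ is supported in $[\nu^3/2,\nu^3]$ and satisfies $|F_c|\le Cz^2/\nu$ and $|F_c''|\le C/\nu$.

Consider the even pairs
$$
(T_2,W_2)=\big(\psi''''g+2\psi''g''+\psi g'''',\ -\psi g''\big),\qquad(T_a,W_a)=\eta\,(T_1,W_1)+(T_2,W_2).
$$
Bernstein's inequality gives $|g^{(j)}|\le CB^{-j/2}$ for $j\le5$, while $\psi$ and its derivatives are bounded by powers of $\nu$. Together with \eqref{eq:T1} this shows that
\begin{equation}\label{eq:Ta}
|T_a|\le C\eta\min\{1,\nu z\},\qquad\int\av{|\nabla T_a|^2}\,dz\le C\eta^2\nu .
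\end{equation}
By Lemma~\ref{lem:rolls}(ii), $\av{W_2T_1}=0$, and the flux of $(T_a,W_a)$ is
\begin{equation}\label{eq:Fa}
F_a=\eta^2F_1+\nu\omega(z/\nu)-\nu\omega(z/\delta)+F_c+E .
\end{equation}
The remainder $E$ is supported in $[0,\nu^3]$. Each of its terms is bounded by $1/B$ times a power of $\nu$, so $|E|\le B^{-1/2}$.

\noindent\textbf{Step 2.} \emph{The flux is made constant.} For $0\le z\le h/2$ put
$$
\Phi_0=\nu\big(1-\omega(z/\nu)\big)-\big(1-\omega(z/2)\big)\big(\eta^2F_1+F_c\big).
$$
This function vanishes on $[0,1]$ and equals $\nu$ for $z\ge h^{1/2}$. It is nonnegative. Indeed, by \eqref{eq:F1} we have $\eta^2F_1+F_c\le0$ on $[1,B]$, and $\Phi_0\ge\nu-C$ for $z\ge B$. As $F_1(0)=F_1'(0)=0$, we also have $|\Phi_0''|\le C\eta^2$. By \eqref{eq:Fa},
$$
F_a+\Phi_0-\nu=-\nu\omega(z/\delta)+E_0,\qquad E_0=\eta^2\omega(z/2)F_1+E,
$$
and both $\sup|E_0|$ and $\int|E_0|$ are at most $C\eta^2$.

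We extend $T_a$ and $W_a$ to the upper half of the layer as odd functions about $z=h/2$. This gives an even pair with the evenly extended flux $F_a$. We extend $\Phi_0$ and $E_0$ evenly as well. Fix an even function $\beta\in C_c^\infty(-1,1)$ with integral $1$, and put
$$
\Phi=\Phi_0-\beta(z-h/2)\int_0^hE_0\,dz,\qquad\bar T(z)=1+\int_0^z(F_a+\Phi-\nu)\,ds .
$$
Then
\begin{equation}\label{eq:Tbar}
\bar T'=-\nu\omega(d/\delta)+E_1,\qquad\int_0^hE_1\,dz=0,\qquad\sup|E_1|+\int_0^h|E_1|\,dz\le C\eta^2 .
\end{equation}
Since $\nu\delta\int_0^\infty\omega=\frac12$, we have $\bar T(h)=0$.

The function $\Phi$ satisfies the assumptions of Lemma~\ref{lem:fill} with $\sigma=C\eta$. Let $T_b$ be the temperature which that lemma gives for $p=1$. We also need a second pair with the flux $\Phi$, but with a large dissipation. Take a very large even multiple $k$ of $k_0$ which does not occur in $T_a$, and the pair \eqref{eq:mode} with the profile $\eta k^{-3}\beta(z-h/2)$. Its temperature is bounded by $C\eta$, its dissipation is at least $c\eta^2k^2>\nu$, and its flux $F_k$ is $O(\eta^2k^{-2})$ in $C^2$. Since $\Phi\ge\nu/2$ on the support of $F_k$, we can apply Lemma~\ref{lem:fill} to $\Phi-F_k$ with $p=3$. Let $T_c$ be the sum of these two temperatures. For $0\le\alpha\le\pi/2$ define
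$$
T^\alpha=\bar T+T_a+T_b\cos\alpha+T_c\sin\alpha .
$$
The four summands have no wavenumber in common. Hence
$$
\av{W[T^\alpha]\,T^\alpha}-\av{T^\alpha}'=F_a+\Phi-\bar T'\equiv\nu\qquad\text{for every }\alpha .
$$

\noindent\textbf{Step 3.} \emph{The maximum principle.} By \eqref{eq:Ta}, and since $T_b=T_c=0$ where $d\le1$,
$$
|T^\alpha-\bar T|\le C\eta\min\{1,\nu d\}.
$$
In particular $T^\alpha$ has the correct boundary values. By \eqref{eq:Tbar}, $|\bar T-\frac12|\le C\eta^2$ where $d\ge\delta$. For $z\le\delta$ the same formula gives $\frac14\nu z\le1-\bar T\le\frac12+C\eta^2$. Near the upper plate we use $\bar T(h-z)=1-\bar T(z)$. It follows that $0\le T^\alpha\le1$ if $\eta$ is small.

\noindent\textbf{Step 4.} \emph{The dissipation balance.} Let $D(\alpha)=\int_0^h\av{|\nabla T^\alpha|^2}\,dz$. We have
$$
\int_0^h\nu^2\omega(d/\delta)^2\,dz=\varrho\,\nu,\qquad\text{where}\quad\varrho=\frac43\int_0^\infty\omega^2<1 .
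$$
By orthogonality, \eqref{eq:Ta}, \eqref{eq:Tbar}, and Lemma~\ref{lem:fill}, we obtain $D(0)\le(\varrho+C\eta^2)\nu$. This is less than $\nu$ if $\eta$ is small. On the other hand $D(\pi/2)>\nu$, by the choice of $k$. So $D(\alpha)=\nu$ for some $\alpha$, and the corresponding $T^\alpha$ is admissible.
\end{proof}

Undoing the scaling in Lemma~\ref{lem:final} and recalling Theorem~\ref{thm:upper}, we arrive at the main result.

\begin{theorem}\label{thm:main}
There are universal constants $c$, $C$, and $\Ra_0$ such that, for all $\Ra\ge\Ra_0$, $L_1\ge1$, and $L_2>0$,
$$
c\,\Ra^{1/3}(\ln\ln\Ra)^{1/6}\le\mathcal N(\Ra)\le C\,\Ra^{1/3}(\ln\ln\Ra)^{1/6}.
$$
The lower bound is achieved by $C^1$ temperatures which do not depend on $x_2$.
\end{theorem}

\section{Relation to the bound without a logarithm.}\label{sec:CM}

We keep the variables of Section~\ref{sec:scaling} and take $L_1=L_2=1$, which is the setting of \cite{CM}. There the bound $\Nus\le C\Ra^{1/3}$ is deduced from the estimate
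\begin{equation}\label{eq:CM}
\big|\av{W[\theta]\,\theta}(z)\big|\le C\quad\text{for }0\le z\le1,\qquad\text{whenever }|\theta|\le1\text{ and }\av\theta=0,
\end{equation}
with $C$ independent of $h$. The estimate is restated in this form, and used, in \cite[Section 2.2]{Seis}.

\begin{corollary}\label{cor:CM}
Estimate \eqref{eq:CM} is false. It remains false if $\theta$ is required to be of the form $T-\av T$ with $T$ admissible.
\end{corollary}
\begin{proof}
Take $T$ from Lemma~\ref{lem:final} and $\theta=T-\av T$. Then $|\theta|\le1$ and $W[\theta]=W[T]$. By \eqref{eq:adm},
$$
\int_0^1\av{W[\theta]\,\theta}\,dz=\nu+\av T(1)-1\ge c(\ln\ln h)^{1/6}-1,
$$
which is unbounded as $h\to\infty$.
\end{proof}

\begin{remark}
We indicate where the loss occurs in \cite{CM}; the corollary does not depend on this remark. Proposition~2.3 of that paper, in the numbering of the arXiv version, concerns the integral
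$$
\int_0^\infty(\psi_t*\rho)\cdot\big(\psi_t*F(\cdot,t)\big)\,\frac{dt}t,
$$
where $\psi$ is the gradient of the Poisson kernel. It extends a bilinear estimate of Coifman and Meyer by allowing $F$ to depend on the scale $t$. A bounded $F$ can then resonate with $\rho$ at every scale. Let $\rho$ be the function \eqref{eq:riesz}, and let $F(x,t)=\cos k_jx$ for $1\le k_jt\le2$, with $F=0$ for other $t$. Both functions are bounded independently of $J$. Yet each of the $J$ scales contributes the same positive multiple of $J^{-1/2}$ to the mean of the integral, which is therefore of order $\sqrt J$.
\end{remark}

\begin{remark}
The factor $(\ln\ln\Ra)^{1/6}$ is too small to be observed in any experiment. Its meaning is that the Malkus bound, if true for all solutions of \eqref{eq:B} with $\Pra=\infty$, depends on information in the temperature equation beyond Definition~\ref{def:adm}. In view of Corollary~\ref{cor:CM} we regard that bound as open.
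\end{remark}

\end{document}
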